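# The best constant in the quantitative Brunn–Minkowski inequality for convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Harutyunyan's conjecture that the optimal constants in the Figalli–Maggi–Pratelli stability inequalities for convex bodies in $\mathbb R^n$ have order $n^2$. In every even dimension $n\ge 8$ we find them exactly: $2n^2$ for the Wulff inequality and $8n^2$ for the Brunn–Minkowski inequality. The proof applies Xi's reverse-to-forward principle to the overlap of two bodies, and uses the centered logarithmic Minkowski inequality of Liu, Sun and Xiong. We also find the asymptotically best stability constant in the Prékopa–Leindler inequality for log-concave functions.

## 1. Introduction

Let $K,L\subset\mathbb R^n$ be convex bodies, $n\ge2$. Write $|K|$ for volume, $h_K$ for the support function, $S_K$ for the surface area measure, and $V_1(K,L)=\frac1n\int h_L\,dS_K$. Thus $nV_1(K,L)$ is the anisotropic perimeter of $K$ with Wulff shape $L$. Let $K',L'$ be the dilates of $K,L$ of volume one. Set
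$$
\delta(K,L)=V_1(K',L')-1,\qquad A(K,L)=\min_{x}|K'\,\triangle\,(L'+x)|,\qquad \sigma=\max\Big\{\frac{|K|}{|L|},\frac{|L|}{|K|}\Big\}.
$$
Minkowski's first inequality (the Wulff inequality) says that $\delta\ge0$, with equality only for homothetic bodies.

Let $W_n$ and $B_n$ be the smallest constants such that, for all convex bodies in $\mathbb R^n$,
$$
\delta(K,L)\ge \frac{A(K,L)^2}{W_n},\qquad 
\frac{|K+L|^{1/n}}{|K|^{1/n}+|L|^{1/n}}-1\ge \frac{A(K,L)^2}{B_n\,\sigma^{1/n}}.
$$

### Previous results

Figalli, Maggi and Pratelli [FMP1, FMP2] proved these inequalities, in which the exponent $2$ is optimal, with constants polynomial in $n$. The bounds were improved to $O(n^7)$ by Segal [Se], to $O(n^6)$ by Harutyunyan [H], and to $O(n^{5.5})$ by Kolesnikov and Milman [KM].

The method of [KM] gives $n^5$ times the square of the Kannan–Lovász–Simonovits constant. This is $O(n^5\log n)$ by Klartag's bound [Kl], and even a dimension-free bound yields only $O(n^5)$.

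Harutyunyan conjectured that the true order of both constants is $n^2$ [H, Conjecture 1.4]; see also [B, Section 2]. Segal observed that this order would follow from Dar's conjecture [D], which Xi and Leng [XL] proved in the plane.

### New results

**Theorem 1.** *Let $n\ge8$, let $K,L\subset\mathbb R^n$ be convex bodies, and put $\tau=|L|^{1/n}/(|K|^{1/n}+|L|^{1/n})$. Then*
$$
\delta(K,L)\ge\frac{A(K,L)^2}{2n^2}\tag{1}
$$
*and*
$$
\frac{|K+L|^{1/n}}{|K|^{1/n}+|L|^{1/n}}-1\ \ge\ \tau(1-\tau)\frac{A(K,L)^2}{2n^2}\ \ge\ \frac{A(K,L)^2}{8n^2\sigma^{1/n}}.\tag{2}
$$
*For even $n\ge 8$ the constants are best possible:*
$$W_n=2n^2,\qquad B_n=8n^2.$$
*For odd $n\ge9$ we have $2n^2-2\le W_n\le 2n^2$ and $8n^2-8\le B_n\le 8n^2$. For $2\le n\le7$, (1) and (2) hold with $n^2$ replaced by $8n$.*

This proves Harutyunyan's Conjecture 1.4. No symmetry or smoothness is assumed.

For the Prékopa–Leindler inequality, $L^1$ stability for log-concave functions in $\mathbb R^n$ is due to Böröczky and De [BD]. The sharp exponent is due to Figalli, van Hintum and Tiba [FHT], and Machado and Ramos [MR] recently gave another approach. To our knowledge, the optimal dependence on $n$ was not known.

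**Theorem 2.** *Let $n\ge1$ and $0<\tau<1$. Let $f,g$ be log-concave probability densities on $\mathbb R^n$ with barycenter $0$. Let $H$ be integrable with $H((1-\tau)x+\tau y)\ge f(x)^{1-\tau}g(y)^\tau$ for all $x,y$. Put $\varepsilon=\frac{1}{\tau(1-\tau)}\log\int H$. Then*
$$
\|f-g\|_1\le\sqrt{8(n+1)\,\varepsilon}+6\varepsilon .
$$
*The coefficient $8(n+1)$ cannot be replaced by any number smaller than $8n$.*

We do not treat nonconvex sets, and we do not prove Dar's conjecture.

### Method

Xi's reverse-to-forward principle [X, Lemma 4.1] proves an inequality for support functions by examining an extremizer. The extremizer solves a Minkowski-type equation, which identifies the ratio of two surface area measures. A *reverse* inequality for that ratio then finishes the proof.

We apply this scheme to a worst counterexample to (1). Its Euler–Lagrange equation says that $dS_K/dS_L$ oscillates by at most $\sqrt{8\delta}$. The reverse inequality barely permits such a small oscillation, and forces the cone-volume measures of $K$ and $L$ to be very close. Concavity of the overlap shows that they cannot be that close. The use of extremizers in stability problems is also in the spirit of the selection principle of Cicalese and Leonardi [CL].

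Theorem 2 has a direct proof by convex hulls. Applied to indicator functions, it also gives the order $n^2$, but not the best constants.

The one deep input to both proofs is the recent preprint of Liu, Sun and Xiong [LSX]. It extends to centered bodies the logarithmic Minkowski inequality, which was conjectured in [BLYZ] and proved for symmetric bodies in [O]. We state the two forms we need in (3) and (14). Standard facts about convex bodies are in [Sch].

## 2. The reverse inequality

A body is *centered* if its centroid is the origin. Its cone-volume measure is $dV_K=\frac1n h_K\,dS_K$, of total mass $|K|$. By [LSX, Theorem 1.2], centered convex bodies $K,L$ of volume one satisfy
$$
\int\log\frac{h_K}{h_L}\,dV_L\ge0.\tag{3}
$$

The following is a centered form of Xi's reverse inequality, with a remainder term.

**Lemma 3.** *Let $K,L$ be centered and of volume one. Suppose $dS_K=\psi\,dS_L$, where $\psi$ lies between two positive constants. Put*
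$$
\rho=\frac{dV_K}{dV_L}=\psi\,\frac{h_K}{h_L},\qquad T=\int(1-\rho)_+\,dV_L .
$$
*Then $\int\log\psi\,dV_L\le-2T^2$.*

*Proof.* By (3), $\int\log\psi\,dV_L\le\int\log\rho\,dV_L$. The right side is minus the relative entropy of $V_L$ with respect to $V_K$. The number $T$ is the total variation distance between these probability measures. Apply Pinsker's inequality. ∎

## 3. Proof of (1)

Fix $n\ge8$ and suppose (1) fails. Both sides are continuous in the Hausdorff metric, so it fails for two polytopes $K,L_0$ of volume one. We take $K$ centered.

### Step 1. An extremal counterexample

Let $u_1,\dots,u_N$ be the distinct unit vectors that are outer facet normals of $K$ or $L_0$. For $h\in\mathbb R^N$ put
$$
P(h)=\{x:\langle x,u_i\rangle\le h_i\ \text{for all } i\},\qquad v(h)=|P(h)| .
$$
The set $\Omega=\{v>0\}$ is an open convex cone. For $h\in\Omega$, let $na_i(h)$ be the $(n-1)$-volume of $P(h)\cap\{\langle x,u_i\rangle=h_i\}$. We use the standard identities
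$$
\partial_iv(h)=na_i(h),\qquad a(h)\cdot h=v(h),\qquad \sum_i a_i(h)u_i=0 .
$$

On $\Omega\times\Omega$ define
$$
\mu(k',h')=\max_x\,|P(k')\cap(P(h')+x)|^{1/n}.
$$
This function is positive, homogeneous of degree one, and nondecreasing in each coordinate. It is also concave, and hence continuous. Indeed, a Minkowski convex combination of two such intersections lies in the intersection given by the same combination of the parameters $(k',h',x)$, so the Brunn–Minkowski inequality applies.

Put $k_i=h_K(u_i)>0$ and $\alpha=a(k)$. If $v(h)=1$, then $\alpha\cdot h\ge V_1(K,P(h))\ge1$. On $\{v=1\}$ consider
$$
J(h)=1-\mu(k,h)^n-n\sqrt{(\alpha\cdot h-1)/2}.
$$
Since $A(K,P(h))=2(1-\mu(k,h)^n)$, the function $J$ is positive at the vector of support numbers of $L_0$.

We claim that $J$ attains its maximum. Translating $P(h)$ does not change $J$, and replacing $h$ by the support numbers of $P(h)$ does not decrease it. So we may take a maximizing sequence of vectors of support numbers with $h\ge0$ and $J(h)>0$. Along it $\alpha\cdot h\le2$, so $h_i\le2/\alpha_i$ for each facet normal $u_i$ of $K$. The polytopes $P(h)$, and therefore the vectors $h$, stay bounded. Any limit point has $v=1$ and is a maximizer.

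Fix a maximizer $h$ such that $L=P(h)$ is centered and $h_i=h_L(u_i)>0$. Write
$$
\beta=a(h),\qquad M=\mu(k,h)^n,\qquad m=1-M,\qquad \delta=\alpha\cdot h-1=\delta(K,L),\qquad \kappa=\sqrt{8\delta}.
$$
Since $J(h)>0$, we have $m>0$. So $L$ is not a translate of $K$, and $\delta>0$. The inequality $J(h)>0$ now gives
$$
0<\kappa<\frac{4m}{n}\le\frac m2 .\tag{4}
$$

### Step 2. The first variation of the overlap

Since $\mu$ is concave and homogeneous, there are $\xi,\eta\in\mathbb R^N$ with
$$
M^{1-1/n}\mu(k',h')\le\xi\cdot k'+\eta\cdot h'\quad\text{on }\Omega\times\Omega,\tag{5}
$$
with equality at $(k,h)$. Evaluating at $(k,h)$ and at $(h,h)$ gives
$$
\xi\cdot k+\eta\cdot h=M,\qquad (\xi+\eta)\cdot h\ge M^{1-1/n}.\tag{6}
$$

We also have
$$
0\le\xi_i\le\alpha_i,\qquad 0\le\eta_i\le\beta_i .\tag{7}
$$
The lower bounds follow from (5) and the monotonicity of $\mu$. For the upper bounds, note that cutting a piece off $L$ reduces the overlap by at most the volume of that piece. Thus, as $t\downarrow0$,
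$$
M-nt\beta_i+o(t)\le\mu(k,h-te_i)^n\le M^{1-n}(M-t\eta_i)^n=M-nt\eta_i+o(t),
$$
where the second inequality is (5). Hence $\eta_i\le\beta_i$. Cutting $K$ instead gives $\xi_i\le\alpha_i$.

Put $p=\eta\cdot h$ and $q=1-p$. By (6) and (7),
$$
\xi\cdot k=M-p,\qquad 0\le p\le M,\qquad m\le q\le1 .\tag{8}
$$

### Step 3. The Minkowski-type equation

By (5), the function
$$
\widetilde J(h')=1-M^{1-n}(\xi\cdot k+\eta\cdot h')^n-n\sqrt{(\alpha\cdot h'-1)/2}
$$
is at most $J$ on $\{v=1\}$ and equals $J$ at $h$. So $h$ also maximizes $\widetilde J$ on this set. As $\delta>0$, the function $\widetilde J$ is smooth near $h$, and its gradient at $h$ is $-n(\eta+\alpha/\kappa)$.

The curve $t\mapsto(h+te_i)/v(h+te_i)^{1/n}$ lies in $\{v=1\}$ and has velocity $e_i-\beta_ih$ at $t=0$. Therefore $(\alpha+\kappa\eta)\cdot(e_i-\beta_ih)=0$ for every $i$. That is,
$$
\alpha+\kappa\eta=b\,\beta,\qquad\text{where } b=1+\delta+\kappa p .\tag{9}
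$$

If $\beta_i=0$, then $\alpha_i=\xi_i=\eta_i=0$ by (7) and (9). Let $\mathbb E$ denote expectation with respect to $V_L$, which gives mass $\beta_ih_i$ to $u_i$. On its support define, coordinatewise,
$$
\psi=\frac{\alpha}{\beta},\qquad \chi=\frac\eta\beta,\qquad \zeta=\frac\xi\beta,\qquad r=\frac kh,\qquad\rho=\psi r .
$$
Then $dS_K=\psi\,dS_L$, and
$$
\psi=b-\kappa\chi,\qquad0\le\chi\le1,\qquad\mathbb E\chi=p,\qquad0\le\zeta\le\psi\le b .\tag{10}
$$
In particular $\psi\ge1-\kappa>0$. So Lemma 3 applies, with $T=\mathbb E(1-\rho)_+$.

### Step 4. Applying the reverse inequality

We prove that
$$
M>\tfrac15\qquad\text{and}\qquad bT\le\delta .\tag{11}
$$

Put $\theta=\kappa/(1+\delta)$ and $w=\delta/(1+\delta)$. By (4) and (8), $\theta\le q/2$. Also,
$$
\frac{\theta^2}{8}=w-w^2,\qquad \log(1+\delta)=-\log(1-w)\ge w+\frac{w^2}2 .
$$

We have $b=(1+\delta)(1+\theta p)$ and $b-\kappa=(1+\delta)(1-\theta q)$. By (10) and concavity of the logarithm,
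$$
\mathbb E\log\psi\ge p\log(b-\kappa)+q\log b=\log(1+\delta)-\Lambda,
$$
where
$$
\Lambda=-p\log(1-\theta q)-q\log(1+\theta p)=\int_0^\theta\frac{pq\,s}{D(s)}\,ds,\qquad D(s)=(1-sq)(1+sp).
$$
Lemma 3 therefore gives
$$
2T^2\le\Lambda-w-\frac{w^2}{2}.\tag{12}
$$
Note that $D(s)\ge1-sq\ge1-q^2/2$ for $0\le s\le\theta$.

Suppose $q\ge4/5$. Then
$$
1-\frac{q^2}2-4pq=\frac72q^2-4q+1>0 .
$$
So $D\ge4pq$, and $\Lambda\le\theta^2/8<w$. This contradicts (12). Hence $m\le q<4/5$, which is the first claim in (11).

It follows that $D(s)>2/3$ on $[0,\theta]$. With $z=q-p$ we have $4pq=1-z^2$ and $D(s)=1-sz-s^2pq$. Thus
$$
4pq-D(s)=(sz-z^2)+s^2pq\le\frac{s^2}4+\frac{s^2}4 .
$$
Consequently $4pq/D(s)\le1+\frac34s^2$, and
$$
\Lambda\le\frac{\theta^2}8+\frac{3\theta^4}{64}\le w-w^2+3w^2 .
$$
By (12), $T\le\frac{\sqrt3}2w$. Since $\theta p\le pq/2\le1/8$, we get
$$
bT\le(1+\theta p)\frac{\sqrt3}{2}\,\delta\le\frac{9\sqrt3}{16}\,\delta\le\delta .
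$$
This proves (11).

### Step 5. The contradiction

Subtracting the two relations in (6) gives
$$
M^{1-1/n}-M\le\xi\cdot(h-k)=\mathbb E[\zeta(1-r)] .
$$
Write $1-r=(1-\rho)+r(\psi-1)$. By (10), and since $\mathbb E[\zeta r]=\xi\cdot k=M-p$, we obtain
$$
M^{1-1/n}-M\le bT+(b-1)(M-p).\tag{13}
$$

By (4), $\delta=\kappa^2/8\le\kappa(1-M)/16$. Together with (9) and (11), this bounds the right side of (13) by
$$
\delta+(\delta+\kappa p)(M-p)\le\delta(1+M)+\frac{\kappa M^2}4\le\frac{\kappa}{16}(1+3M^2).
$$

For the left side, use $\log(1/M)\ge2(1-M)/(1+M)$ and (4):
$$
M^{1-1/n}-M\ge\frac Mn\log\frac1M\ge\frac{2Mm}{n(1+M)}>\frac{\kappa M}{2(1+M)} .
$$

Comparing the two bounds gives
$$
0<(1+M)(1+3M^2)-8M=(1-M)(1-6M-3M^2).
$$
Hence $M<1/6$, contradicting (11). This proves (1). ∎

## 4. The rest of Theorem 1

**Low dimensions.** Let $2\le n\le7$ and $|K|=|L|=1$. Taking the product of both bodies with $[0,1]^{8-n}$ leaves $A$ unchanged and multiplies $\delta$ by $n/8$. So (1) in dimension eight gives $\delta(K,L)\ge A(K,L)^2/(16n)$.

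**Proof of (2).** We pass from the Wulff inequality to Brunn–Minkowski as in [FMP2]. Let
$$S=(1-\tau)K'+\tau L'=\frac{K+L}{|K|^{1/n}+|L|^{1/n}}.$$
Then $|S|=(1-\tau)V_1(S,K')+\tau V_1(S,L')$. Divide by $|S|^{(n-1)/n}$ and apply (1):
$$
|S|^{1/n}-1=(1-\tau)\delta(S,K)+\tau\delta(S,L)\ge\frac{(1-\tau)A(S,K)^2+\tau A(S,L)^2}{2n^2}.
$$
Now use $(1-\tau)x^2+\tau y^2\ge\tau(1-\tau)(x+y)^2$ and the triangle inequality for $A$. This gives the first inequality in (2). The second follows from $\tau(1-\tau)\ge1/(4\sigma^{1/n})$. For $n\le7$, the same argument works with $16n$ in place of $2n^2$.

**Sharpness.** Let $i=\lfloor n/2\rfloor$ and $j=n-i$. Consider the boxes of volume one
$$
K=[0,1]^n,\qquad L=[0,e^{jt}]^i\times[0,e^{-it}]^j .
$$
As $t\downarrow0$,
$$
A(K,L)=2(1-e^{-ijt})\sim2ijt,\qquad \delta(K,L)=\frac{ie^{jt}+je^{-it}}n-1\sim\frac{ijt^2}2,
$$
and
$$
\tfrac12|K+L|^{1/n}-1=\cosh(jt/2)^{i/n}\cosh(it/2)^{j/n}-1\sim\frac{ijt^2}8 .
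$$
Thus $W_n\ge8ij$ and $B_n\ge32ij$. Finally, $4ij$ equals $n^2$ for even $n$ and $n^2-1$ for odd $n$. ∎

## 5. Proof of Theorem 2

Put $d=n+1$. Write points of $\mathbb R^d$ as $z=(x,t)$, and let $d\nu=e^{-t}\,dx\,dt$. Call a convex body $P\subset\mathbb R^d$ *$\nu$-centered* if $\int_Pz\,d\nu=0$. Translations multiply $\nu$ by constants, so every body has a $\nu$-centered translate.

For a convex body $R$, let $s_R$ be the image under the Gauss map of the measure $\nu(R)^{-1}e^{-t}\,d\mathcal H^{d-1}$ on $\partial R$. It is unchanged when $R$ is translated. The divergence theorem gives $\int u\,ds_R(u)=-e_d$. If $R$ is $\nu$-centered, it also gives $\int h_R\,ds_R=d$.

For $\nu$-centered bodies $P,R$ and every $p>0$, [LSX, Theorem 1.5] states that
$$
\frac1d\int h_P^{\,p}\,h_R^{1-p}\,ds_R\ge\Big(\frac{\nu(P)}{\nu(R)}\Big)^{p/d}.\tag{14}
$$
That theorem is phrased in terms of $\Psi(P)=\min_y\int_Pe^{-\langle y,z\rangle}dz$. For a $\nu$-centered body the minimum is attained at $y=e_d$, so $\Psi(P)=\nu(P)$. Letting $p\downarrow0$ in (14) gives
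$$
\int h_R\log\frac{h_P}{h_R}\,ds_R\ge\log\frac{\nu(P)}{\nu(R)}.\tag{15}
$$

**A weighted deficit.** For arbitrary convex bodies $P,R$ define
$$
\mathcal E_R(P)=\int(h_P-h_R)\,ds_R-\log\frac{\nu(P)}{\nu(R)} .
$$
Since $\int u\,ds_R=-e_d$, this is invariant under separate translations of $P$ and $R$. If both are $\nu$-centered, then (15) and the inequality $y-1-\log y\ge(y-1)^2/(2\max\{y,1\})$ give
$$
\mathcal E_R(P)\ge\int\frac{(h_P-h_R)^2}{2\max\{h_P,h_R\}}\,ds_R .
$$
In particular, $\mathcal E_R(P)\ge0$ for all bodies.

Still assuming that $P,R$ are $\nu$-centered, put $X=\int|h_P-h_R|\,ds_R$. Cauchy–Schwarz gives $X^2\le2\mathcal E_R(P)(d+X)$, and hence
$$
\int|h_P-h_R|\,ds_R\le\sqrt{2d\,\mathcal E_R(P)}+2\mathcal E_R(P).\tag{16}
$$

**The estimate for bodies.** Given convex bodies $P,Q$, let $R=(1-\tau)P+\tau Q$ and
$$
\varepsilon'=\frac1{\tau(1-\tau)}\log\frac{\nu(R)}{\nu(P)^{1-\tau}\nu(Q)^\tau}.
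$$
With $E_1=\mathcal E_R(P)$ and $E_2=\mathcal E_R(Q)$, we have
$$
\varepsilon'=\frac{E_1}\tau+\frac{E_2}{1-\tau}\ge\big(\sqrt{E_1}+\sqrt{E_2}\big)^2\ge E_1+E_2 .
$$

Now translate $P,Q,R$ separately so that each is $\nu$-centered. This does not change $E_1$ or $E_2$. Let $C=\operatorname{conv}(P\cup Q)$, so that $2h_C-h_P-h_Q=|h_P-h_Q|$. By (16) and $\mathcal E_R(C)\ge0$,
$$
\log\frac{\nu(C)^2}{\nu(P)\nu(Q)}=\int|h_P-h_Q|\,ds_R+E_1+E_2-2\mathcal E_R(C)\le\sqrt{2d\,\varepsilon'}+3\varepsilon' .
$$

Let $\pi_P=e^{-t}\mathbf 1_P/\nu(P)$. Since $P\subset C$,
$$
\|\pi_P-\pi_C\|_1=2\Big(1-\frac{\nu(P)}{\nu(C)}\Big)\le2\log\frac{\nu(C)}{\nu(P)},
$$
and likewise for $Q$. Therefore
$$
\|\pi_P-\pi_Q\|_1\le\sqrt{8d\,\varepsilon'}+6\varepsilon' .\tag{17}
$$
The same bound holds for the marginals on $\mathbb R^n$. These are the marginals for the original bodies $P,Q$, each translated to have barycenter $0$.

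**Passing to functions.** The convex set $\{(x,t):e^{-t}\le f(x)\}$ has $\nu$-measure one, and the restriction of $\nu$ to it has marginal density $f$. Exhaust its interior by increasing convex bodies $P_j$, and choose $Q_j$ similarly for $g$.

The body $(1-\tau)P_j+\tau Q_j$ lies in $\{e^{-t}\le H(x)\}$, so its $\nu$-measure is at most $\int H$. Also $\nu(P_j),\nu(Q_j)\to1$. Hence the corresponding deficits satisfy $\limsup_j\varepsilon'_j\le\varepsilon$. By dominated convergence, the marginals of $\pi_{P_j}$ and $\pi_{Q_j}$ converge in $L^1$ to $f$ and $g$, and their barycenters converge to $0$. Passing to the limit in the marginal form of (17) proves the inequality.

**Sharpness.** Let $f$ and $g$ be uniform on $[-\frac12,\frac12]^n$ and $e^s[-\frac12,\frac12]^n$. The smallest admissible $H$ has integral $e^{-n\tau s}(1-\tau+\tau e^s)^n$. As $s\downarrow0$, we get $\varepsilon\sim ns^2/2$ and $\|f-g\|_1=2(1-e^{-ns})\sim2ns$. So $\|f-g\|_1^2/\varepsilon\to8n$. ∎
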